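\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand\PP{\mathbb P}\newcommand\FF{\mathbb F}\newcommand\KK{\mathbb K}
\newcommand\QQ{\mathbb Q}\newcommand\ZZ{\mathbb Z}\newcommand\HH{\mathbb H}
\newcommand\kk{\mathbf k}\newcommand\LL{\mathbf L}
\newcommand\cA{\mathcal A}\newcommand\cC{\mathcal C}\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}\newcommand\cJ{\mathcal J}\newcommand\cR{\mathcal R}
\newcommand\cY{\mathcal Y}
\newcommand\dist{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Non-unirationality of instanton moduli]{Moduli of symplectic instanton vector bundles of large charge on $\PP^3$ are not unirational}
\author{Claude}
\date{Autonomous unpublished manuscript}

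\begin{abstract}
Whether the moduli spaces of instanton bundles on $\PP^3$ are unirational is a question that goes back to the ADHM construction. We consider the main component $I^0_{n,r}$ of the moduli space of symplectic instantons of rank $2r$ and charge $n$. For every $r\ge1$ and all sufficiently large $n$ we prove that its quotient by $PGL(4)$ is not uniruled. Hence $I^0_{n,r}$ is neither unirational nor rationally connected. This includes the classical case of mathematical instantons of rank 2.
\end{abstract}

\maketitle

\section{Introduction}

A {\it symplectic $(n,r)$-instanton} is an algebraic vector bundle $E$ of rank $2r$ on $\PP^3$ which carries a symplectic form and satisfies
$$c_2(E)=n,\qquad h^0(E)=h^1(E(-2))=0.$$
The integer $n$ is its charge, and $I_{n,r}$ stands for the moduli space of these bundles. For $r=1$ one recovers the space $I_n$ of mathematical instantons. By \cite{AW}, \cite{ADHM}, anti-self-dual $\mathbf{Sp}(r)$-connections on $S^4$ give rise to such bundles and are described by a system of quadratic matrix equations. One would like to write the general instanton in terms of rational functions of free parameters. This is the problem of the rationality, or at least unirationality, of the moduli space.

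The space $I_n$ is rational for $n=1,2,3,5$ (see \cite{H}, \cite{ES}, \cite{Ka}), and Markushevich and Tikhomirov \cite{MT2} showed that it is unirational for $n=4,6,7$. Rationality in arbitrarily large charge was announced in the preprints \cite{MT1}, \cite{HT}. Irreducibility and smoothness of $I_n$ are the subject of \cite{T1}, \cite{T2}, \cite{JV}; we make no use of these results. For $r\ge2$, components of the expected dimension were studied by Bruzzo, Markushevich and Tikhomirov \cite{BMT1}, \cite{BMT2}.

We work with the {\it main component} $I^0_{n,r}$ of $I_{n,r}$. It is the one containing the physical instantons built from $n$ small, widely separated instantons of charge one \cite{CWS}. Let $X_{n,r}$ be its birational quotient by $PGL(4)$.

\begin{theorem}\label{main}
For every $r\ge1$ there is an integer $n_0(r)$ such that $X_{n,r}$ is not uniruled for all $n\ge n_0(r)$. For these $n$, the variety $I^0_{n,r}$ is neither unirational nor rationally connected, and $I^0_{n,r}\dashrightarrow X_{n,r}$ is its maximal rationally connected fibration.
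\end{theorem}

So every rational curve through a very general point of $I^0_{n,r}$ comes from moving the bundle by automorphisms of $\PP^3$. In particular, the rationality statements of \cite{MT1}, \cite{HT} cannot hold in large charge. We do not estimate $n_0(r)$, nor do we determine the Kodaira dimension of $X_{n,r}$.

Our tool is reduction modulo $p$, in the tradition of Matsusaka \cite{Ma} and Koll\'ar \cite{Ko}. We construct a valuation of the function field of $X_{n,r}$ whose residue field has a generically finite map to a product of elliptic curves. The instantons involved are concentrated near $n$ lines, as in \cite{CWS}, but now many of the lines meet. Two meeting lines deform to a conic, and the elliptic curves express incidences between such conics.

Section \ref{notation} fixes the notation, and Section \ref{general} defines $I^0_{n,r}$. In Section \ref{padic} we attach an instanton to a $p$-adic configuration of lines and obtain a criterion of non-uniruledness, Theorem \ref{criterion}. Section \ref{explicit} constructs the configurations, and Section \ref{last} verifies the criterion for them.

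\section{Notation and conventions}\label{notation}

We work over an algebraically closed field $\kk$ of characteristic 0. Theorem \ref{main} does not depend on its choice. Let $\PP^3=P(V)$, where $V$ has coordinates $(\zeta_0,\zeta_1,s)$ with $s\in\kk^2$. Put $\zeta=\zeta_1/\zeta_0$ and $\ell_\infty=\{\zeta_0=\zeta_1=0\}$. The lines disjoint from $\ell_\infty$ are the graphs of the polynomials $P(\zeta)=P'+\zeta P''$ with values in $\kk^2$. They form an affine 4-space $\LL$, on which we set
$$\det P=P'\wedge P'',\qquad (P,Q)=\det(P+Q)-\det P-\det Q.$$
Two lines $P,Q$ meet if and only if $\det(P-Q)=0$. The vector fields on $\LL$ induced by $\mathfrak{pgl}(V)$ are called {\it conformal}. By Liouville's theorem, in characteristic 0 they are the polynomial fields $F$ for which the form $v\mapsto(dF(v),v)$ is at each point a multiple of $\det$. The standard symplectic form on $\kk^{2r}$ is $\omega$. The same notation is used over other rings.

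For an odd prime $p$ we put $\FF=\overline{\FF}_p$, and $W$ is its ring of Witt vectors. We shall need three facts about fields.

\begin{lemma}\label{disjoint}
Let $E_1,\dots,E_k$ be spaces of linear forms on $\mathbb A^N_\FF$ with pairwise zero intersections, and let $K_j/\FF(E_j)$ be extensions of degree less than $p$. Then the induced extensions of $\FF(\mathbb A^N)$ are linearly disjoint.
\end{lemma}
\begin{proof}
Pass to Galois closures; their degrees are prime to $p$. The branch divisor of the $j$-th one is defined by a polynomial in $E_j$, so no two branch divisors share a component. By purity, the intersection of one closure with the compositum of the others is an \'etale Galois cover of $\mathbb A^N$ of degree prime to $p$. It is therefore trivial.
\end{proof}

\begin{lemma}\label{residue}
Let $K_0\subset K_1$ be valued fields and $a\in K_1$ an integral element. Suppose that any two $K_0$-embeddings of $K_1$ in a valued field give $a$ the same residue. Then the residue $\bar a$ is purely inseparable over the residue field of $K_0$.
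\end{lemma}
\begin{proof}
Let $O_i$ be the valuation rings and $k_i$ the residue fields. If the assertion fails, some prime ideal of $k_1\otimes_{k_0}k_1$ misses $\bar a\otimes1-1\otimes\bar a$. Let $\mathfrak P$ be its preimage in $O_1\otimes_{O_0}O_1$, and $\mathfrak Q\subset\mathfrak P$ a minimal prime. By flatness both copies of $O_1$ embed in the quotient by $\mathfrak Q$. A valuation ring dominating this quotient at $\mathfrak P$ contradicts the hypothesis.
\end{proof}

\begin{theorem}[Ohm \cite{O}]\label{ohm}
Given a valuation of $K(t)$, its residue field is either algebraic over the residue field of $K$, or is a field of rational functions in one variable over a finite extension of it.
\end{theorem}

\section{Generalities on ADHM data and definition of $I^0_{n,r}$}\label{general}

As recalled in \cite[Section 3]{BMT1}, $I_{n,r}$ is the quotient by $GL(n)/\{\pm1\}$ of a locally closed set $MI_{n,r}$ of {\it hyperwebs of quadrics}, that is, of symmetric $n\times n$ matrices with entries in $\wedge^2V^\vee$.

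An {\it ADHM datum} consists of a symmetric matrix $B=(B_{ij})$ with entries in $\LL$ and of polynomials $\phi_1,\dots,\phi_n$ in $\zeta$, of degree at most 1 and with values in $\kk^{2r}$, such that
\begin{equation}\label{adhm}
E_{ij}(\zeta):=\sum_kB_{ik}(\zeta)\wedge B_{kj}(\zeta)+\omega(\phi_i(\zeta),\phi_j(\zeta))=0,\qquad i\ne j.
\end{equation}
Let $M_{n,r}$ be the scheme of these data. For $v=(1,\zeta,s)$ consider the vectors
$$\alpha_i(v)=\big((B_{ki}(\zeta)-\delta_{ki}s)_{k},\ \phi_i(\zeta)\big)$$
of the symplectic space $(\kk^2)^n\oplus\kk^{2r}$, and extend them linearly to $V$. By \eqref{adhm}, the symplectic products $A_{ij}(v,v')$ of $\alpha_i(v)$ and $\alpha_j(v')$ form a hyperweb $A$, whose value at $\ell_\infty$ is the unit matrix. It lies in $MI_{n,r}$ when the $\alpha_i(v)$ are independent for each $v\neq0$ and span the whole space as $v$ varies. Conversely, every $A\in MI_{n,r}$ with this value at $\ell_\infty$ comes from a datum, unique up to $Sp(2r)$. For $r=1$ this is Barth's slice \cite{B}, and the linear algebra is the same for all $r$.

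Call a datum {\it diagonal} if $\phi=0$ and $B$ is diagonal with pairwise disjoint lines as entries. If $\det P\ne0$, the map $Q\mapsto P\wedge Q$ from $\LL$ to the quadratic polynomials is surjective, with kernel $\kk P$. Hence $M_{n,r}$ is smooth of dimension $\binom n2+4n(r+1)$ along the irreducible set of diagonal data. Let $M^0_{n,r}$ be the component containing this set.

Near a diagonal datum there are solutions with arbitrary small $\phi$ and with off-diagonal entries of order $\phi^2$. For general $\phi$ the $\phi_i$ vanish nowhere on $\PP^1$ and, if $n\ge r$, their values span $\kk^{2r}$. So these solutions define instantons.

\begin{definition}
The component of $I_{n,r}$ dominated by $M^0_{n,r}$ is denoted by $I^0_{n,r}$, and its preimage in $MI_{n,r}$ by $MI^0_{n,r}$.
\end{definition}

With $G=GL(n)\times SL(V)$ we have $\kk(X_{n,r})=\kk(MI^0_{n,r})^G$ and
\begin{equation}\label{d}
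d:=\dim MI^0_{n,r}-\dim G=4n(r+1)-r(2r+1)-15.
\end{equation}

\section{Instantons attached to a $p$-adic configuration of lines}\label{padic}

\subsection{Nodes and stars}
Let $\cC=\{P_1,\dots,P_n\}\subset\LL(W)$ have distinct reductions $\ell_1,\dots,\ell_n$. A {\it cluster} is the set of all $\ell_i$ through a point lying on at least two of them. A {\it node} is a pair $\{i,j\}$ with $\det(P_i-P_j)\in p^2W$. We assume:
\begin{enumerate}
\item[(C1)] no cluster lies over $\zeta=\infty$, and $p$ is large in terms of the maximal size of a cluster;
\item[(C2)] the nodes contained in any one cluster are pairwise disjoint.
\end{enumerate}
The second part of (C1) allows us, by B\'ezout's theorem, to apply Lemma \ref{disjoint} to the extensions attached to single clusters below.

For $i,j,k$ in a cluster over $\zeta_{ij}\in\FF$, put
$$\eta_{ij}=P_i''-P_j'',\qquad c_{ij}=p^{-1}\det(P_i-P_j)\bmod p,\qquad \kappa_{ijk}=\eta_{ij}\wedge\eta_{jk}\bmod p.$$
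Thus $v_{ij}:=\ell_i-\ell_j=(\zeta-\zeta_{ij})\bar\eta_{ij}$, and $c_{ij}=0$ exactly for nodes. To two nodes $e=\{1,2\}$, $e'=\{3,4\}$ of a cluster we attach the matrix
$$M_{ee'}(a,b)=\begin{pmatrix}c_{13}&\kappa_{123}a&0&\kappa_{134}b\\ \kappa_{123}a&c_{23}&\kappa_{234}b&0\\0&\kappa_{234}b&c_{24}&\kappa_{124}a\\ \kappa_{134}b&0&\kappa_{124}a&c_{14}\end{pmatrix}.$$
Its determinant is $f_{ee'}(a^2,b^2)$, where
\begin{gather*}
f_{ee'}(\alpha,\beta)=c-Q\alpha-Q'\beta+(K\alpha-K'\beta)^2,\\
c=c_{13}c_{14}c_{23}c_{24},\qquad K=\kappa_{123}\kappa_{124},\qquad K'=\kappa_{134}\kappa_{234},\\
Q=\kappa_{123}^2c_{14}c_{24}+\kappa_{124}^2c_{13}c_{23},\qquad Q'=\kappa_{134}^2c_{23}c_{24}+\kappa_{234}^2c_{13}c_{14}.
\end{gather*}
The discriminant of $f_{ee'}$ with respect to $\beta$ is
\begin{equation}\label{disc}
\Delta_{ee'}(\alpha)=4K'(Q'K+QK')\alpha+Q'^2-4cK'^2.
\end{equation}

\begin{definition}\label{star}
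A {\it star} $g$ with centre $e_0$ and leaves $e_1,\dots,e_h$, $h\ge0$, is a set of nodes of one cluster such that $\kappa_{ijk}\ne0$ for any three of their lines, and such that the polynomial $\alpha\prod_{\nu=1}^h\Delta_{e_0e_\nu}(\alpha)f_{e_0e_\nu}(\alpha,0)$ has $3h+1$ distinct roots. Its curve is
$$\cD_g=\{(a_e)_{e\in g}\ |\ f_{e_0e_\nu}(a_{e_0}^2,a_{e_\nu}^2)=0,\ \nu=1,\dots,h\}.$$
\end{definition}

\begin{lemma}\label{curve}
The curve $\cD_g$ is integral, and:

(i) the differentials $da_e$, $d(a_e^2)$, $e\in g$, are linearly independent over $\FF$;

(ii) at its generic point $M_{e_0e_\nu}$ has rank 3, and $M_{e_\nu e_\mu}$ is invertible for distinct leaves;

(iii) if $h\ge3$, then $\FF(a_e^2:e\in g)$ contains the function field of an elliptic curve.
\end{lemma}
\begin{proof}
Put $\alpha=a_{e_0}^2$, $\beta_\nu=a_{e_\nu}^2$ and $\Delta_\nu=\Delta_{e_0e_\nu}$. The fields $\FF(\alpha,\beta_\nu)=\FF(\alpha,\sqrt{\Delta_\nu})$ are independent quadratic extensions of $\FF(\alpha)$. In their compositum each of $\alpha,\beta_1,\dots,\beta_h$ has a simple zero at which the others are units. So these functions are independent modulo squares, and $\cD_g$ is integral. The sign changes of the $a_e$ and of the $\sqrt{\Delta_\nu}$ separate the differentials in (i).

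The rank in (ii) is 3 because $\partial f_{e_0e_\nu}/\partial\beta\ne0$. Next, $1,\beta_\nu,\beta_\mu,\beta_\nu\beta_\mu$ are independent over $\FF(\alpha)$, and $f_{e_\nu e_\mu}(\beta_\nu,\beta_\mu)$ has a nonzero coefficient at the last of them. For (iii), take $\sqrt{\Delta_1\Delta_2\Delta_3}$.
\end{proof}

Let $Y_i=(\xi_i,\psi_i)$ be pairs of polynomials of degree 1 in $\zeta$, with 2 and $2r$ components, whose coefficients are independent indeterminates. Let $\KK$ be an algebraic closure of $\FF(Y_1,\dots,Y_n)$. For $i,j$ in a cluster set
$$z_{ij}=(\xi_i-\xi_j,v_{ij})=(\xi_i-\xi_j)(\zeta_{ij})\wedge\bar\eta_{ij},\qquad w_{ij}=\omega(\psi_i(\zeta_{ij}),\psi_j(\zeta_{ij})).$$
We orient the nodes, so that $z_e$ and $w_e$ make sense. For $e$ running through a star they are algebraically independent.

\begin{lemma}\label{critical}
The function $h_g=\sum_{e\in g}(\frac12z_ea_e^2+w_ea_e)$ has critical points on $\cD_g$ that are not defined over $\FF$. They are nondegenerate, conjugate over $\FF(z_e,w_e)$, and satisfy $z_ea_e+w_e\ne0$ for each leaf $e$. If $\sum(z'_ea_e+w'_e)da_e$ vanishes at all of them, then $(z',w')$ is a multiple of $(z,w)$.
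\end{lemma}
\begin{proof}
The triples $(a,z,w)$ with $\sum(z_ea_e+w_e)da_e=0$ form a vector bundle over the smooth part of $\cD_g$. Its projection to the $(z,w)$-space is generically \'etale, as the functions $\frac12(a_{e_0}-\mathrm{const})^2$ show. Since all $da_e$ are nonzero, $z_ea_e+w_e$ does not vanish identically on it if $h>0$. Finally, the quotient of $\sum(z'_ea_e+w'_e)da_e$ by $dh_g$ has no pole on the smooth projective model of $\cD_g$. So it is constant, and Lemma \ref{curve}(i) applies.
\end{proof}

\subsection{Solution of the ADHM equations}
For $i\ne j$ choose a direct complement $N_{ij}=N_{ji}$ in $\LL(W)$ to $P_i-P_j$ if $\ell_i\cap\ell_j=\emptyset$, and to the span of $P_i-P_j$ and the constant $\eta_{ij}$ otherwise. We look for solutions of the form
$$B_{ii}=P_i+x_i,\qquad B_{ij}=u_{ij}\eta_{ij}+B'_{ij},\qquad B'_{ij}\in N_{ij},$$
where $u_{ji}=-u_{ij}$, and $u_{ij}=0$ if $\ell_i\cap\ell_j=\emptyset$.

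Modulo $p$, the map $Q\mapsto(P_i-P_j)\wedge Q$ identifies $N_{ij}$ with the space of quadratic polynomials in the first case, and with those vanishing at $\zeta_{ij}$ in the second. By the implicit function theorem, there are unique series $B'_{ij}$ with coordinates in $W[[x,\phi,u]]$ that make $E_{ij}$ zero in the first case and a constant polynomial $F_{ij}$ in the second. They lie in $\mathfrak m^2$, where $\mathfrak m=(p,x,\phi,u)$, and vanish for $u=\phi=0$. Evaluation at a lift of $\zeta_{ij}$ gives
\begin{equation}\label{F}
F_{ij}\equiv\big(pc_{ij}+z_{ij}(x)\big)u_{ij}+\sum_k\kappa_{ikj}u_{ik}u_{kj}+w_{ij}(\phi)\pmod{\mathfrak m^3}.
\end{equation}
Here $k$ runs through the cluster of $i,j$. Indeed, three pairwise meeting lines that are not concurrent are coplanar, and then their vectors $\bar\eta$ are proportional. The construction commutes with the diagonal sign matrices in $O(n)$.

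Consider the two-dimensional regular local ring
$$\cR=W(\KK)[[\sigma,\epsilon]]/(\sigma^2\epsilon-p).$$
Lift $\xi,\psi$ to the Witt vectors $W(\KK)$ and substitute
$$x=p\sigma^2\xi,\quad\phi=p\sigma\psi,\quad u_e=pa_e\ \text{ for nodes},\quad u_{ij}=p\sigma U_{ij}\ \text{ for the other pairs}.$$
Put $U_e=0$ for nodes. Divide $F_{ij}$ by $p^2\sigma^2$ if $\{i,j\}$ is a node $e$, and by $p^2\sigma$ otherwise. By (C2), the equations become, up to multiples of $\sigma\epsilon$,
\begin{align}
z_ea_e+w_e+\sum_k\kappa_{ikj}U_{ik}U_{kj}+\epsilon\,C_e(a)&=0,\label{eq1}\\
(M(a)U)_{ij}+\sigma\Big(w_{ij}+\sum_k\kappa_{ikj}U_{ik}U_{kj}\Big)+\sigma^2z_{ij}U_{ij}&=0.\label{eq2}
\end{align}
Here $C_e$ is a polynomial over $\FF$ of degree at most 3 in the variables $a$ of all the nodes. The symmetric matrix $M(a)$ is block diagonal, and $M(0)$ is invertible. Namely, split each cluster into its nodes and its remaining single lines. There is one block for each pair of these parts, and for two nodes it is $M_{ee'}(a_e,a_{e'})$.

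Now fix a set $\cG$ of stars with at least three leaves each, no two of which share a node. In this section every other node is treated as a star without leaves, whose critical point is $a_e=-w_e/z_e$.

For $\sigma=\epsilon=0$, equations \eqref{eq1}--\eqref{eq2} describe the critical points of
$$\sum_g h_g(a)+\tfrac12\,{}^tU M(a)U.$$
For each star take a point $a$ as in Lemma \ref{critical}. By completing squares near it, the term of the block $M_{e_0e_\nu}$ becomes $\theta_\nu^2f_{e_0e_\nu}$ plus a nondegenerate form in three further coordinates. Set those coordinates and all the other blocks of $U$ equal to zero, and let $\theta_\nu^2$ be the Lagrange multipliers of $h_g$ on $\cD_g$. The multipliers are nonzero by Lemma \ref{critical}. All other blocks of $M(a)$ are invertible, by Lemma \ref{curve}(ii) and because the points of different stars of a cluster are independent generic points. So we have a nondegenerate critical point.

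Hensel's lemma now gives a solution $(a,U)$ over $\cR$, hence an ADHM datum over $\cR$. Let $A$ be its hyperweb.

\begin{proposition}\label{onmain}
This datum is a point of $M^0_{n,r}$ over the fraction field of $\cR$.
\end{proposition}
\begin{proof}
In this proof $\xi,\psi$ also serve as coordinates. Substitute $(p\xi,p\psi,pu)$ for $(x,\phi,u)$ in $F_{ij}$ and divide by $p^2$. We get a $p$-adic formal scheme whose special fibre $S$ has the equations
$$(c_{ij}+z_{ij})u_{ij}+\sum_k\kappa_{ikj}u_{ik}u_{kj}+w_{ij}=0.$$
It is \'etale over the $(\xi,\psi)$-space at the following two points. At $s_0$ we have $u=\psi=0$ and $\xi$ general. The point $s_1\in S(\KK((\sigma)))$ is the reduction of our solution modulo $\epsilon$.

It suffices to show that $s_0$ and $s_1$ lie on one component of $S$. Indeed, the \'etale part of that component is the special fibre of a connected smooth affine formal scheme. Its ring of functions is a domain carrying an ADHM datum. This datum specializes both to a diagonal one and, over the completion of $\cR_{(\epsilon)}$, to ours.

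The scheme $S$ is a fibre product with one factor for each cluster. A factor involves only the values of the $Y_i$ of its lines at the $\zeta$-coordinate of the cluster. By Lemma \ref{disjoint}, we may treat each factor separately. So fix a cluster, and let $\cY$ be the scheme with coordinates $\sigma,\xi,\psi,a,U$ defined by its equations \eqref{eq1}--\eqref{eq2} with $\epsilon=0$. Over $\sigma\ne0$ it is the product of our factor with $\mathbb G_m$.

Let $T$ be a set of leaves of the stars of the cluster, and discard the other leaves. Define an irreducible subvariety $\cY_T\subset\cY\cap\{\sigma=0\}$ as the closure of the following set. The point $a$ is general on the product of the curves of the truncated stars. The blocks of $U$ attached to $T$ lie in the kernels of the $M_{e_0e_\nu}$, and the others vanish. Finally $\psi$ is arbitrary, and $\xi$ satisfies the independent linear equations \eqref{eq1}. As shown above, $\cY$ is smooth at the general point of $\cY_T$.

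Let $T'$ be obtained from $T$ by adding a leaf $e_\nu$ with centre $e_0$. Take a general point of $\cY_{T'}$ at which the new block of $U$ vanishes. It also lies on $\cY_T$. There the Jacobian matrix with respect to $(a,U)$ has corank one, caused by $M_{e_0e_\nu}$. The $\sigma$-derivative of the four equations of this block is $(w_{ij})_{i\in e_0,j\in e_\nu}$. This vector is not in the image of $M_{e_0e_\nu}$, since $\psi$ is independent of $a$. Hence $\cY$ is smooth at this point, and $\cY_T,\cY_{T'}$ lie on one component.

By induction our solution lies on the same component as $\cY_\emptyset$. The latter contains the smooth points $a=U=\psi=0$ with $\xi$ general, and these remain on $\cY$ as $\sigma$ varies.
\end{proof}

\subsection{A criterion of non-uniruledness}
Regard the $\ell_i$ as planes in $V$. We call them {\it stable} if $\sum_i\dim(\ell_i\cap V')<\frac n2\dim V'$ for every subspace $0\ne V'\ne V$, and {\it asymmetric} if no nontrivial element of $PGL(V)$ permutes them. Both properties persist over extensions of $\FF$. Write $a_e(\epsilon)\in\KK[[\epsilon]]$ for the reduction of $a_e\in\cR$ modulo $\sigma$.

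\begin{theorem}\label{criterion}
Assume that the $\ell_i$ are stable and asymmetric, and that the series $a_e(\epsilon)$, $e\in g\in\cG$, generate a field of transcendence degree at least $d$ over $\FF$. Then $X_{n,r}$ has dimension $d$ and is not uniruled.
\end{theorem}
\begin{proof}
Extend the $\sigma$-adic valuation to an algebraic closure $\Omega$ of the fraction field of $\cR$. Take for $\kk$ the algebraic closure of $W[1/p]$ in $\Omega$. The definition of $A$ gives
\begin{equation}\label{shape}
A_{ii}\equiv\lambda_i\pmod p,\qquad A_{ij}\equiv u_{ij}\mu_{ij}\pmod{p^2}\quad(i\ne j).
\end{equation}
Here $\lambda_i$ is a 2-form with kernel $\ell_i$, and $\mu_{ij}$ is the exterior product of $\zeta_0$ with an equation of the plane through $\ell_i,\ell_j$. The point $\ell_i\cap\ell_j$ is not in the kernel of $\mu_{ij}$, so $\lambda_i,\lambda_j,\mu_{ij}$ are independent.

Let $A',A''$ be the images of $A$ under two $\kk$-embeddings of $\Omega$ in an algebraically closed valued field. Suppose that $A''={}^th(\gamma A')h$ with $(h,\gamma)\in G$. We claim that $(h,\gamma)$ is integral, and that $a_e'^2$ and $a_e''^2$ have the same residue for every node $e$.

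The polynomials $\det A'$ and $\det A''$ both reduce to $\prod\lambda_i$. Write $\gamma=\gamma_1t\gamma_2$ with $\gamma_1,\gamma_2\in SL(V)$ integral and $t$ diagonal. Suppose that $t$ is not integral. Stability, applied to the flag defined by $t$, says that $\gamma_2\prod\lambda_i$ has a monomial which $t$ multiplies by an element of absolute value greater than 1 (the Hilbert--Mumford computation, \cite[Proposition 4.3]{GIT}). So $\|\gamma\det A'\|>1$, and likewise $\|\gamma^{-1}\det A''\|>1$. This is incompatible with $\det A''=(\det h)^2\gamma\det A'$. Hence $\gamma$ is integral. Its reduction permutes the $\ell_i$, so it is a scalar, which we absorb in $h$.

At a suitable integral bivector, the value of $A''$, multiplied by the inverse of its value at $\ell_\infty$, is a matrix that is diagonal modulo $p$ and whose eigenvalues have distinct residues. It is diagonalized by a matrix congruent to 1 modulo $p$. The same holds for $\gamma A'$, with the same residues, and $h$ conjugates one matrix to the other. Hence $h=h_1h_0h_2$ with $h_1\equiv h_2\equiv1\pmod p$ and $h_0$ diagonal. By the first congruence in \eqref{shape}, the entries of $h_0$ have residues $\pm1$. So the residues of $A'_{ij}/p$ and $A''_{ij}/p$ agree up to sign modulo $\lambda_i,\lambda_j$. This proves the claim.

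Let $Z$ be the smallest closed $G$-invariant $\kk$-variety of hyperwebs containing $A$. It lies in the closure of $MI^0_{n,r}$ by Proposition \ref{onmain}. By the claim, the stabilizer of $A$ is bounded, hence finite. So $K_0=\kk(Z)^G$ has transcendence degree at most $d$, with equality only if $Z$ is the whole closure. Evaluation at $A$ embeds $K_0$ in $\Omega$. By Rosenlicht's theorem, two $K_0$-embeddings of $\Omega$ send $A$ into one orbit. Thus, by the claim and Lemma \ref{residue}, all $a_e(\epsilon)^2$ are purely inseparable over the residue field $k_0$ of $K_0$. It follows that both $k_0/\FF$ and $K_0/\kk$ have transcendence degree $d$, and $K_0=\kk(X_{n,r})$.

Suppose that $X_{n,r}$ is uniruled, so that $K_0$ has a finite extension $K(t)$. Extend the valuation to it. By Theorem \ref{ohm}, $k_0\subset k_1(t')$, where $k_1$ has transcendence degree $d-1$ over $\FF$. By \eqref{eq2}, for $g\in\cG$ the point $(a_e(\epsilon))_{e\in g}$ lies on $\cD_g$, and it is generic there. By Lemma \ref{curve}(iii), a Frobenius power of it yields a $k_1(t')$-point of an elliptic curve defined over $\FF$. Such a point is defined over $k_1$. Hence all these $a_e(\epsilon)$ are algebraic over $k_1$, contrary to the hypothesis.
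\end{proof}

\section{Explicit construction of configurations}\label{explicit}

We construct an infinite, periodic, infinitesimally rigid configuration of lines. Its double points come in groups of five, which differ by fractions of a period. In a piece about $p$ periods long, such double points collide modulo $p$.

\subsection{A polygon}
Let $\HH$ be the algebra of rational Hamilton quaternions, $\mathbb S=\{J\in\HH\,|\,J^2=-1\}$ the rational unit sphere, and $\iota=\sqrt{-1}$ a scalar. Identify $\LL(\QQ(\iota))$ with $\HH\oplus\iota\HH$ so that
\begin{equation}\label{norm}
\det(x+\iota y)=|x|^2-|y|^2+2\iota\langle x,y\rangle
\end{equation}
and each isotropic plane $(J+\iota)\HH$ consists of the polynomials vanishing at some point $\zeta_J\in\PP^1$. Two lines $x+\iota y$ then meet over $\zeta_J$ if and only if they have the same $x-Jy$.

Fix an Euler circuit in the complete graph on 11 vertices. Its 55 edges are called {\it types}. It visits each vertex $u$ five times; number the visits by $\nu=0,\dots,4$. Each visit joins two {\it consecutive} types. Choose distinct $J_u\in\mathbb S$, and $q_u\in\HH$. For each type $\tau$, define $P_\tau=x_\tau+\iota y_\tau$ by the equations
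\begin{equation}\label{polygon}
x_\tau-J_uy_\tau=q_u+\nu
\end{equation}
at its two ends $u$, where $\nu$ is the visit to $u$ that contains $\tau$. For a line $P$ with imaginary part $y_\tau$, an end $u$ of $\tau$, a type $\tau'$ at $u$ and a point $J$ of the sphere, put
$$P[J,\tau']=P+(J+\iota)(y_{\tau'}-y_\tau).$$
As $\tau'$ varies we obtain ten concurrent lines $P_i$, in five pairs. Given distinct rational numbers $t_0,\dots,t_4$, set
\begin{equation}\label{c}
c_{ij}=(t_\nu-t_{\nu'})\,(1,P_i-P_j)
\end{equation}
for $i$ in the pair $\nu$ and $j$ in the pair $\nu'\ne\nu$, where $1\in\HH$. We call $J\in\mathbb S$ {\it admissible at $u$} if, for all such $t_\nu$, the $c_{ij}$ are nonzero and the five pairs satisfy the conditions of Definition \ref{star} over $\mathbb C$, with any choice of centre. A change of the coordinate $\zeta$ does not affect this notion.

\begin{lemma}\label{generic}
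The $q_u$ can be chosen so that:

(i) lines $P_\tau$ of distinct, non-consecutive types are disjoint;

(ii) for $\tau\ne\tau'$, the quaternion $y_\tau-y_{\tau'}$ is neither real nor purely imaginary;

(iii) $y_\tau,y_{\tau'},y_{\tau''}$ are linearly independent if $\tau',\tau''\ne\tau$ meet $\tau$ at different ends;

(iv) all points of a Zariski neighbourhood of $J_u$ in $\mathbb S$ are admissible at $u$;

(v) at one vertex $u_0$, the five differences $y_{\tau'}-y_\tau$ of consecutive types generate a lattice $\Lambda_0$ of rank 4 which contains the differences of all types at $u_0$.
\end{lemma}
\begin{proof}
By varying the $q_{u'}$, $u'\ne u$, the ten $y_\tau$ at $u$ can be given arbitrary values. So (i)--(iii) hold for general $q$, except possibly (iii) for a triangle $u,u',u''$. In that case, up to an additive constant,
$$y_{u'u''}-y_{uu'}=(J_{u''}-J_{u'})^{-1}(J_{u''}-J_u)(y_{uu''}-y_{uu'}).$$
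The factor is not real, since three points of a sphere are not collinear. This gives (iii).

For (iv), the slopes $P_i''\in\mathbb C^2$ of the ten lines at $J_u$ are likewise general. Take two pairs with $t_\nu-t_{\nu'}=1$. The roots of $f_{ee'}(\alpha,0)$ are $c_{13}c_{23}/\kappa_{123}^2$ and $c_{14}c_{24}/\kappa_{124}^2$. The leading coefficient in \eqref{disc} is not identically zero, as one sees on $\kappa_{124}=0$, and the root of $\Delta_{ee'}$ has a pole along $\kappa_{234}=0$. So these three roots are distinct nonconstant rational functions of the slopes of the leaf $e'$. For general slopes, then, no ratio of roots attached to different leaves is real. This is a Zariski open condition on the real parameters. It implies admissibility, because a change of the $t_\nu$ multiplies the roots of each leaf by a nonzero real number.

Finally, the choices satisfying (v) are Zariski dense: take general differences, and then one $y_\tau$ of each pair general in the lattice they generate.
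\end{proof}

To a line $P=x+\iota y$ we attach the 2-sphere $\Sigma_P=\{x-Jy\}\subset\HH_{\mathbb R}$, where $J$ runs through the real unit sphere. We write $\dist(o,P)$ for the distance from $o\in\HH_{\mathbb R}$ to $\Sigma_P$.

\begin{lemma}\label{caps}
There are $R_0,\delta>0$ and finitely many open caps on the real unit sphere with the following property. If $P$ has imaginary part $y_\tau$ and $\dist(o,P)\ge R_0$, then, for some end $u$ of $\tau$ and all $J$ in one of the caps,
$$\dist(o,P[J,\tau'])\le\dist(o,P)-\delta\qquad\text{for all types }\tau'\ne\tau\text{ at }u.$$
\end{lemma}
\begin{proof}
Let $\theta$ be the unit vector pointing from $x$ to $o$. Put $b_\tau=\operatorname{Im}(\theta\bar y_\tau)$ and $\chi_\tau(J)=\langle J,b_\tau\rangle+|b_\tau|\ge0$. Up to an error that tends to zero as $\dist(o,P)\to\infty$,
$$\dist(o,P)-\dist(o,P[J,\tau'])=\chi_{\tau'}(J)-\chi_\tau(J).$$
By compactness it suffices to find, for each $\theta$, an end $u$ and a point $J$ making these nine differences positive. If $b_\tau=0$, then $\theta\in\mathbb Ry_\tau$, all $b_{\tau'}$ are nonzero, and a general $J$ will do. Otherwise take $J=-b_\tau/|b_\tau|$. The difference is then positive unless $b_{\tau'}$ is a multiple of $b_\tau$, which forces $\theta$ into the span of $y_\tau,y_{\tau'}$. By Lemma \ref{generic}(iii), this cannot happen at both ends.
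\end{proof}

\subsection{A rigid periodic configuration}
Put $N=4r+10$. We use weak approximation for $\mathbb S$ and $SO(3)$ without further mention.

\begin{lemma}\label{lattice}
There are finite sets $\cJ_u\ni J_u$ of points admissible at $u$ such that the lattice
$$\Lambda=\sum_{J\in\cJ_{u_0}}(J-J_{u_0})\Lambda_0$$
lies in a prescribed 2-adic neighbourhood of zero, and:

(i) $(J-J_u)(y_{\tau'}-y_\tau)\in\Lambda$ for all $J\in\cJ_u$ and all types $\tau,\tau'$ at $u$;

(ii) $\cJ_u$ lies on no quadric other than the sphere, and has in each cap $N$ points, no four of them coplanar;

(iii) for every plane $\Pi$, the differences of the points of $\cJ_{u_0}\setminus\Pi$ generate the same group as those of $\cJ_{u_0}$;

(iv) two nonzero complex affine functions $l,l'$ are proportional whenever
$$l(J_1)l(J_2)l'(J_3)l'(J_4)=l'(J_1)l'(J_2)l(J_3)l(J_4)$$
for all $J_1,\dots,J_4\in\cJ_{u_0}$ with $J_1+J_2=J_3+J_4$.
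\end{lemma}
\begin{proof}
Take a small 2-adic neighbourhood of $J_{u_0}$, and let $\Gamma$ be generated by the $J-J_{u_0}$ with $J$ admissible in it. The 2-adic closure of $\Gamma$ is open. For an odd prime $q$, its $q$-adic closure is generated by the differences of points of the $q$-adic sphere. It is unbounded and invariant under rotations, so it equals $\QQ_q^3$. Hence $\Gamma\Lambda_0$ contains all 2-adically small elements of $\HH$.

For $u\ne u_0$, choose $\cJ_u$ satisfying (ii) and so close to $J_u$ 2-adically that the vectors in (i) lie in $\Gamma\Lambda_0$. Then a large enough finite set $\cJ\ni J_{u_0}$ of admissible points of our neighbourhood ensures (i) and (ii).

For (iv), fix a nondegenerate rational rectangle $J_1+J_2=J_3+J_4$ in the neighbourhood; reflections in two orthogonal planes provide one. Add to $\cJ$ so many of its rotated copies that the identities for them imply the identities for all $\gamma\in SO(3,\mathbb C)$. No divisor on this group is a pullback under two of the maps $\gamma\mapsto\gamma J_k$, since two of their stabilizers generate the group. So $l/l'$ has no zeros or poles on the complex sphere, and it is constant.

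For (iii), let $\Gamma_0$ be the group generated by the differences of $\cJ$. By (ii), removing a plane from $\cJ$ replaces $\Gamma_0$ by a subgroup of finite index. Let $\mathcal Q$ be the finite set of primes dividing these indices. Choose general rational rotations $\gamma_1,\gamma_2,\gamma_3$, close to 1 at 2, and so close to 1 at each $q\in\mathcal Q$ that $\gamma_iJ-J\in q\Gamma_0\otimes\ZZ_{(q)}$ for $J\in\cJ$. Put $\cJ_{u_0}=\cJ\cup\gamma_1\cJ\cup\gamma_2\cJ\cup\gamma_3\cJ$. At a prime outside $\mathcal Q$, property (iii) holds for each of the four sets, hence for their union. At $q\in\mathcal Q$ it follows from Nakayama's lemma, because no plane contains all of $J,\gamma_1J,\gamma_2J,\gamma_3J$.
\end{proof}

Put $\cA=\bigcup_\tau(P_\tau+\Lambda)$. We take $\Lambda$ so small 2-adically that $1,2,3,4\notin\Lambda$ and that Lemma \ref{generic}(i) holds for all lines of $\cA$. Lines of the same type are disjoint by \eqref{norm}. Thus {\it only lines of consecutive types meet}.

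A {\it link} is a pair $\{P,P[J,\tau']\}$, where $P\in\cA$ has type $\tau$, the types $\tau,\tau'$ are consecutive at $u$, and $J\in\cJ_u$. Both lines lie in $\cA$ by Lemma \ref{lattice}(i). A {\it flex} is a function $F:\cA\to\LL(\mathbb C)$ with $(F(P)-F(Q),P-Q)=0$ for all links $\{P,Q\}$.

\begin{proposition}\label{rigid}
Every flex is the restriction of a conformal vector field.
\end{proposition}
\begin{proof}
For $y\ne0$, four vectors $(J+\iota)y$ with non-coplanar $J$ are independent. So, by Lemma \ref{caps}, a flex is determined by its values on a finite set. Thus the flexes form a finite-dimensional representation of $\Lambda$.

Let $F(P_\tau+\lambda)=\chi(\lambda)F_\tau$ be a nonzero eigenvector. For types consecutive at $u$, with $y=y_{\tau'}-y_\tau$, we have
$$(F_\tau,(J+\iota)y)=\chi\big((J-J_u)y\big)\,(F_{\tau'},(J+\iota)y),\qquad J\in\cJ_u.$$
In particular all $F_\tau$ are nonzero. Take $u=u_0$. By Lemma \ref{lattice}(iv), $\chi((J-J_u)y)$ is constant for $J$ outside a plane, and by (iii) it is identically 1. The five vectors $y$ generate $\Lambda_0$, so $\chi=1$.

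Therefore a flex is given on each type by a polynomial in $x$. Let $k$ be the maximal degree. The link equations show that the parts of degree $k$ coincide; call them $\Phi$. If $\Psi_\tau$ are the parts of degree $k-1$, then
$$\big(d\Phi_x(Jy)+\Psi_{\tau'}(x)-\Psi_\tau(x),\,(J+\iota)y\big)=0.$$
By Lemma \ref{lattice}(ii) this holds on the whole sphere. Its even part in $J$ says that $(d\Phi_x(v),v)$ is a multiple of $|v|^2$ on the hyperplane $y^\perp$. This is so for four independent $y$, hence $\Phi$ is conformal. Subtracting the flex $P\mapsto\Phi(P)$ lowers the degree, and we conclude by induction.
\end{proof}

In particular, the graph of links is connected. It contains an odd cycle, the polygon $\{P_\tau\}$.

\subsection{Reduction modulo $p$}\label{reduction}
Write $\Lambda\cap\QQ=\ZZ\varpi$ with $\varpi>0$, and let $m$ be the order of 1 in $\QQ/\ZZ\varpi$. For $o$ on the real axis, let $\cA(o,\varrho)$ be the finite set of $P\in\cA$ with $\dist(o,P)\le\varrho$. The restrictions to a given finite set of the flexes of larger and larger finite sets stabilize, and the stable ones extend to $\cA$. So Proposition \ref{rigid} gives $R_1$ such that
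\begin{equation}\label{local}
\text{every flex of $\cA(o,R_1)$ is conformal on $\cA(o,R_0)$.}
\end{equation}
Up to translation there are finitely many such pairs of sets. Hence \eqref{local} also holds over $\FF$ for large $p$.

Choose $R\gg R_1$ such that four $\ZZ\varpi$-orbits in $\cA$, affinely spanning $\LL$, have distance from the real axis in $(R,R+\delta]$. This is possible: the number of orbits of one type within distance $R$ grows like $R^3$, whereas a shell whose orbits lie in a hyperplane contains $O(R)$ of them. Then choose $L\gg R$. All these constants are independent of $p$.

Let $p\equiv3\pmod4$ be large, view $\cA$ inside $\LL(W)$, and put $T=p\varpi/m$. Define
$$I=[L,mT-L],\qquad \cC_0=\bigcup_{o\in I}\cA(o,R).$$
Then $|\cC_0|=N_0p+O(1)$, where $N_0$ is the number of orbits within distance $R$ of the axis.

The set $\cC$ is obtained by adding to $\cC_0$ subsets of the four special orbits, consisting of lines within distance $R+\delta$ of $I$. Their sizes are to be distinct, at least $\sqrt p$, and $o(p)$. Viewed in $\FF_p$, each subset is required to have no nontrivial affine symmetry. Such subsets of any given size $k$ in this range exist, since there are at least $\binom{[p/2]}k$ choices and at most $p^2\sum_{j\le k/2+1}\binom pj$ symmetric ones. Finally, we change $\zeta$ by an element of $SL_2(W)$ so that no cluster lies over $\infty$.

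\begin{proposition}\label{config}
For every sufficiently large $n$ there is such a set $\cC$ with $n$ elements, whose reductions are distinct, stable and asymmetric, and which satisfies {\rm(C1)} and {\rm(C2)}.
\end{proposition}
\begin{proof}
Since $\iota\notin\FF_p$, congruences can be checked separately on $x$ and $y$. A difference $x+\iota y$ of two elements of $\cC$ has bounded denominators, bounded $y$ and $\operatorname{Im}x$, and $|\operatorname{Re}x|<p\varpi$. So the reductions are distinct.

Suppose that the difference belongs to a node. If $y\ne0$, then $\langle x,y\rangle$ is $O(p)$ and divisible by $p^2$, hence zero. By Lemma \ref{generic}(ii), $x$ is bounded, and so the two lines really meet. If $y=0$, then $\operatorname{Im}x\ne0$ and
$$(\operatorname{Re}x)^2-kp^2=-|\operatorname{Im}x|^2,$$
with $k$ and $\operatorname{Im}x$ in fixed finite sets. These equations of Pell type are solvable for only $O(\log X)$ primes $p\le X$, and we discard those primes. The ratio of consecutive remaining primes tends to 1. So, by adjusting the four subsets, we obtain every large $n$.

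If two nodes of a cluster shared a line, their other two lines would have a bounded difference and would meet modulo $p$. They would then really meet, although their types are not consecutive. This gives (C2). Two lines of one orbit are disjoint modulo $p$. So a point or a plane is incident to at most $N_0+4$ of the $\ell_i$, which gives (C1).

The lines meeting a given line satisfy an equation of degree at most 2 on $\LL$. Since $R$ is large, $\cC$ contains two disjoint $3\times3\times3\times3$ grids, and the equation cannot hold on the whole of either. So every line misses at least two of the $\ell_i$, and stability follows.

Each orbit reduces into an affine line of $\LL$, and these lines are distinct and parallel. Their closures in the Klein quadric are smooth conics through $\ell_\infty$. The image of a special conic under a symmetry of the $\ell_i$ shares three points with one of the $N_0+4$ conics, and so equals it. Counting points shows that each special conic is preserved. The symmetry thus fixes $\ell_\infty$ and acts affinely on $\LL$. It fixes the four special affine lines pointwise, so it is trivial.
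\end{proof}

It remains to name the stars. Take a link $\{P,P[J,\tau']\}$ belonging to the visit $\nu$ at $u$, and a type $\tau''$ of another visit $\nu'$. By \eqref{polygon} and Lemma \ref{lattice}(i), $P[J,\tau'']+\nu'-\nu\in\cA$. Hence
$$P[J,\tau'']+kT\in\cA\qquad\text{if}\quad kT\equiv\nu'-\nu\pmod{\ZZ\varpi}.$$
This determines $k$ modulo $m$. Its values for the five visits are distinct, and it is prime to $m$ if $\nu'=\nu\pm1$. So the links, taken modulo $mT$, fall into groups of five, and each group passes through one point modulo $p$.

Whenever at least four links of a group lie in $\cC$, we form a star from all of its links that lie in $\cC$, with any centre. The $c_{ij}$ have the form \eqref{c}, with finitely many possibilities for the differences of the $t_\nu$. So admissibility guarantees the conditions of Definition \ref{star} for large $p$. From now on, ``star'' refers to these only.

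For $t$ real, let $\cC(t,\varrho)$ be the set of $P\in\cC_0$ within distance $\varrho$ of some point of $t+T\ZZ$.

\begin{lemma}\label{attach}
Let $P\in\cC$, $o\in I$ and $\varrho=\dist(o,P)\in[R_0,R+\delta]$. Then $P$ lies in $N$ stars all of whose other lines are in $\cC(o,\varrho-\delta)$. Any four of the vectors $v_e$ of the corresponding links $e\ni P$ are independent.
\end{lemma}
\begin{proof}
Use the $N$ points $J$ in the cap given by Lemma \ref{caps}. Each line $P[J,\tau'']+kT$ with $\tau''\neq\tau$ is within distance $\varrho-\delta\le R$ of $o+kT$. Choose $k$ so that $o+kT\in[0,mT)$. Then at most one of the five points $o+kT$ is outside $I$, and it is not $o$.
\end{proof}

\section{Non-uniruledness of $X_{n,r}$}\label{last}

In view of Theorem \ref{criterion} and Proposition \ref{config}, we are left with a computation of transcendence degree. Choose a link $\{1,2\}$ in $\cA(T/2,R_1)$, and let $g_0$ be its star. Let $\cG$ consist of all the stars except $g_0$.

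\begin{theorem}\label{trdeg}
For large $p$, the series $a_e(\epsilon)$, $e\in g\in\cG$, generate a field of transcendence degree at least $d$ over $\FF$.
\end{theorem}

The constant terms will supply $d-1$ parameters, and the terms of order $\epsilon$ the last one. Below, $a_e\in\KK$ denotes the constant term.

\subsection{The linearized equations}
A derivation $D:\FF(Y)\to\KK$ over $\FF$ is a collection of vectors $DY_i=(D\xi_i,D\psi_i)$. It kills the critical point of a star $g$ if and only if
\begin{equation}\label{lin}
\sum_{e\in g}(a_eDz_e+Dw_e)\,da_e=0,
\end{equation}
where the $da_e$ are nonzero vectors of the cotangent line of $\cD_g$ at that point. There are the {\it trivial solutions}
$$D\xi_i=F(\ell_i)+\rho\,\xi_i,\qquad D\psi_i=(\Theta+\rho/2)\psi_i,$$
with $F$ conformal, $\Theta\in\mathfrak{sp}(2r)$ and $\rho$ a scalar. They satisfy $Dz_e=\rho z_e$ and $Dw_e=\rho w_e$.

Fix a line $i$, and let $e=\{i,j\}$ run through its links that belong to stars. The part of \eqref{lin} involving $DY_i$ is a nonzero multiple of
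$$l_e=(D\xi_i,v_e)+\omega\big(D\psi_i(\zeta_e),\,\psi_j(\zeta_e)/a_e\big).$$

\begin{lemma}\label{rank}
Any $4r+4$ of the forms $l_e$ are independent if four of their vectors $v_e$ are. Given $\Gamma_e\in\FF$, any $4r+5$ equations $l_e=\Gamma_e$ are inconsistent if five of their vectors $v_e\oplus\Gamma_e$ are independent.
\end{lemma}
\begin{proof}
By (C2), the stars through $i$ lie in different clusters. So the $\zeta_e$ are distinct, and these stars share no other line. Each $a_e$ is transcendental over the field generated by $Y_i$ and all the $\psi$, since the $z$'s of its star remain free. Hence the coordinates of all the vectors $\psi_j(\zeta_e)/a_e$ are algebraically independent, and we may specialize them. Make them zero for the four, or five, distinguished links. For the other $4r$ links use each vector of a basis twice. The determinant is then nonzero.
\end{proof}

Lemmas \ref{attach} and \ref{rank} give a way to propagate solutions of \eqref{lin}. Let $t_*\in[T/3,2T/3]$. The values of a solution on $\cC(t_*,R_0)$ determine, one line at a time, its values on $\cC(t_*,R)$. Moving $t$ in steps of at most $\delta$, they then determine its values on $\cC(t,R)$ as $t$ increases to $T$, and likewise as $t$ decreases to 0. A centre that has just left $I$ causes no difficulty, because the lines of $\cC_0$ near it are within distance $R$ of earlier centres. Last come the lines of $\cC\setminus\cC_0$. We call this procedure {\it sweeping}. As $N=4r+10$, it still works if three lines, or two lines and a star, may not be used.

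\begin{proposition}\label{kernel}
For large $p$, every solution of \eqref{lin} on $\cC\setminus\{1,2\}$, for the stars contained in this set, is trivial.
\end{proposition}
\begin{proof}
We omit the lines 1 and 2 throughout. For $t\in[T/3,2T/3]$ let $V_t$ be the union of the $\cC(t',R)$ with $T/3\le t'\le t$. By sweeping, restriction from the space of solutions on $V_t$ to that on an earlier set is injective. The dimension of these spaces is bounded independently of $p$. So it is constant on an interval $[t_1,t_2]$ whose length tends to infinity with $p$. Choose $t_*$ in this interval so that $\cC(t_*,R)$ is far from $V_{t_1}$ and from the omitted lines.

Let $K_1$ be the algebraic closure of $\FF(Y_i:i\in V_{t_1})$. The solutions on $V_{t_2}$ have a basis consisting of solutions $D$ whose values on $V_{t_1}$ are defined over $K_1$. We study one such $D$.

Its values can be computed from those on $V_{t_1}$ without using any given line $i\notin V_{t_1}$. Therefore
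\begin{equation}\label{own}
DY_j\ \text{ is algebraic over }K_1(Y_j)\ \text{ for each }j.
\end{equation}
They can also be computed without using any given star $g\subset V_{t_2}\setminus V_{t_1}$. So the equation of $g$ is a consequence of the others. By Lemma \ref{disjoint}, we may conjugate the critical point of $g$ while fixing those of the other stars. Thus $D$ satisfies \eqref{lin} at all the conjugates, and Lemma \ref{critical} gives
\begin{equation}\label{rho}
Dz_e=\rho_gz_e,\qquad Dw_e=\rho_gw_e,\qquad e\in g.
\end{equation}
Applying \eqref{own} to two links of $g$, we see that $\rho_g\in K_1$.

Since $R\gg R_1$, all links of a large connected neighbourhood of $\cA(t_*+kT,R_1)$, $0\le k<m$, belong to such stars. Let $i$ be a line there. By \eqref{own} and \eqref{rho},
$$(D\xi_i-\rho_g\xi_i,\,v_e)\in K_1\qquad\text{for each link }e\in g\text{ through }i.$$
Take five of the $v_e$, any four of them independent. Their linear relation $\sum s_ev_e=0$ gives $\sum s_e\rho_gv_e=0$, because $\xi_i$ is generic over $K_1$. So the five $\rho_g$ have a common value $\rho$. Then $D\xi_i-\rho\xi_i$ is defined over $K_1$, and $\rho_g=\rho$ for every star through $i$. Thus $\rho$ is constant on each neighbourhood. It is the same for all $k$, since the stars join values of $k$ whose difference is prime to $m$. After subtracting a trivial solution, we may assume that $\rho=0$.

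Now $D\xi$ is a flex, so it is conformal on each $\cA(t_*+kT,R_0)$ by \eqref{local}. For a link $e=\{i,j\}$ we also have
$$\omega(D\psi_i(\zeta_e),\psi_j(\zeta_e))+\omega(\psi_i(\zeta_e),D\psi_j(\zeta_e))=0.$$
The algebraic closures of $K_1(Y_i)$ and $K_1(Y_j)$ are linearly disjoint over $K_1$. Hence $D\psi_i(\zeta_e)=\Theta\psi_i(\zeta_e)$ and $D\psi_j(\zeta_e)=-\Theta^*\psi_j(\zeta_e)$, where $\Theta$ is a matrix over $K_1$ and $\Theta^*$ its $\omega$-adjoint. Comparison of three values of $\zeta_e$ shows that $\Theta$ depends only on $i$. Going round an odd cycle gives $\Theta=-\Theta^*$.

We have shown that every solution coincides on $\cA(t_*+kT,R_0)$ with a trivial solution $D_k$, and that the $D_k$ have the same $\rho$. Because of the last fact, they jointly satisfy the equations used in either direction of the sweeping. So the solution equals $D_k$ on the lines of $\cC_0$ within distance $R$ of $[kT,(k+1)T]$. On the overlaps we find $D_k=D_{k+1}$. The last step of the sweeping completes the proof.
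\end{proof}

\subsection{Proof of Theorem \ref{trdeg}}
By Lemma \ref{rank}, the values at the lines 1 and 2 are determined by the others through the stars of $\cG$. Hence the Jacobian matrix of the $a_e$, $e\in g\in\cG$, with respect to $Y$ has rank at least
$$4n(r+1)-15-r(2r+1)-1=d-1.$$
Suppose that the theorem is false. The closure over $\FF$ of the point $a(\epsilon)$ in $\prod_{g\in\cG}\cD_g$ contains the closure of $a(0)$. So the two coincide and have dimension $d-1$. The coefficient of $\epsilon$ in $a(\epsilon)$ is tangent to this variety at its generic point $a(0)$, so it lies in the image of the Jacobian. By \eqref{eq1}--\eqref{eq2}, the point $a(\epsilon)$ satisfies $\sum_{e\in g}(z_ea_e+w_e+\epsilon C_e)\,da_e=0$ on $\cD_g$. Expanding to first order, we obtain a derivation $D$ with
\begin{equation}\label{inhom}
\sum_{e\in g}(a_eDz_e+Dw_e)\,da_e=\sum_{e\in g}C_e(a)\,da_e,\qquad g\in\cG.
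\end{equation}

We examine the dependence of $C_e$ on $a_{12}$ for $e\ne\{1,2\}$. By the sign symmetry, the only monomial of $C_e$ divisible by $a_{12}^2$ is $a_{12}^2a_e$. Let $\Gamma_e$ be its coefficient. To compute it, reduce \eqref{adhm} modulo $p$ and set all variables other than $u_{12},u_e$ equal to zero. If $e$ is disjoint from $\{1,2\}$, the matrix $B$ splits into independent blocks, and $\Gamma_e=0$.

Let $e=\{1,k\}$ with $\ell_2\cap\ell_k=\emptyset$. To lowest order, the equation $E_{2k}=0$ reads
$$(\ell_2-\ell_k)\wedge B_{2k}=-u_{12}u_{1k}\,\bar\eta_{12}\wedge\bar\eta_{1k}.$$
At $\zeta_{1k}$ we have $\ell_2-\ell_k=-(\zeta_{1k}-\zeta_{12})\bar\eta_{12}$, and the leading term of $F_{1k}$ is $u_{12}\bar\eta_{12}\wedge B_{2k}(\zeta_{1k})$. Thus
\begin{equation}\label{Gamma}
\Gamma_{1k}=\frac{\bar\eta_{12}\wedge\bar\eta_{1k}}{\zeta_{1k}-\zeta_{12}}.
\end{equation}

Discard from \eqref{inhom} the stars containing the line 2. The left sides of the remaining equations have coefficients in the algebraic closure $K_2$ of $\FF(Y_i:i\ne2)$. Extend the $z_{12}$-adic valuation to $\KK$. It is trivial on $K_2$, and on the analogous field for the line 1. Each $a_e$ with $e\ne\{1,2\}$ lies in one of these two fields, whereas $a_{12}=-w_{12}/z_{12}$ has a pole, since $g_0\notin\cG$.

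Every $K_2$-linear relation among the left sides holds for the right sides. Divide it by $a_{12}^2$ and pass to residues. It follows that the system remains solvable with $\Gamma_ea_e$ in place of $C_e$. On $\cC\setminus\{1,2\}$ this new system is homogeneous. By Proposition \ref{kernel} we may subtract a trivial solution and assume that $D$ vanishes there. What remains are the equations $l_e=\Gamma_e$ for the links $e\ne\{1,2\}$ through the line 1.

Consider those links that belong to the other end $u$ of the type of the line 1. Their second lines are disjoint from the line 2, also modulo $p$, so \eqref{Gamma} applies. Suppose that the vectors $v_e\oplus\Gamma_e$ did not span $\FF^5$. Then the points $v_e=(\zeta-\zeta_e)\bar\eta_e$ of the quadric $\{\det=0\}\simeq\PP^1\times\PP^1$ would lie on a curve of bidegree $(2,1)$. The equation of this curve is nonzero because \eqref{Gamma} has a pole. So $\cJ_u$ would lie on a second quadric modulo $p$, which Lemma \ref{lattice}(ii) excludes for large $p$. Hence five of these vectors are independent, and by Lemma \ref{rank} the equations are inconsistent. This contradiction proves Theorem \ref{trdeg}. \qed

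\begin{proof}[Proof of Theorem \ref{main}]
For large $n$, Proposition \ref{config} and Theorem \ref{trdeg} supply the hypotheses of Theorem \ref{criterion}. So $X_{n,r}$ has dimension $d>0$ and is not uniruled. It is therefore not dominated by a unirational or rationally connected variety. The general fibres of $I^0_{n,r}\dashrightarrow X_{n,r}$ are orbits of $PGL(4)$, hence unirational, so this map is the maximal rationally connected fibration.
\end{proof}

\end{document}
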